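# Low-Rank Tensors are Pseudorandom

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that there are $n\times n\times n$ tensors of nearly linear rank over a finite field that no efficient algorithm can tell from uniformly random tensors, whose rank is quadratic. Our hypothesis is the average-case hardness of MinRank, a bilinear feasibility problem from cryptography. It follows that tensor rank cannot be approximated within a factor $n^{1-\varepsilon}$. This exponent is optimal; the hardness factor known from $P\ne NP$ is about $1.0005$. The same conclusion holds for border rank, Waring rank, and the multiplicative complexity of cubic forms. It also follows that no natural proof can show a rank lower bound of $n^{1+\varepsilon}$. Over $\mathbb C$, the corresponding hypothesis implies that no polynomial-size constant-free circuit computes an equation for border rank $n^{1+\varepsilon}$. Finally, we obtain smaller, but still polynomial, gaps from learning parity with noise.

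## 1. Introduction

The rank of a $3$-tensor measures how many multiplications a bilinear map requires and how many components are needed to explain a three-way array. Computing it is NP-hard over finite fields and $\mathbb Q$ [Håstad 1990], and over $\mathbb R$ and $\mathbb C$ [Hillar and Lim 2013]. For many purposes, however, a rough estimate would do. Almost all $n\times n\times n$ tensors have rank of order $n^2$. Can one at least distinguish them from tensors of rank $n^{1.01}$?

A positive answer would give an efficient way to certify large rank, which is a basic goal of algebraic complexity theory. A negative answer would rule out essentially all approximation algorithms. We show that the answer is negative under a cryptographic hypothesis. Table I lists the results.

**Table I. Hardness of estimating rank**

| Problem | Result | Hypothesis |
|---|---|---|
| Rank, border rank over $\mathbb F_q$ | No $n^{1-\varepsilon}$-approximation (Theorem 1.5) | MinRank |
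| Waring rank, Chow rank, multiplicative complexity of cubics | No $n^{1-\varepsilon}$-approximation (Corollary 5.1) | MinRank |
| Lower bound $n^{1+\varepsilon}$ over $\mathbb F_q$ | No natural proof (Theorem 1.6) | MinRank |
| Border rank $n^{1+\varepsilon}$ over $\mathbb C$ | No small equation (Theorem 1.7) | Decisional MinRank modulo primes |
| Rank, border rank over $\mathbb F_q$ | No $n^\gamma$-approximation for some $\gamma>0$ (Theorem 1.8) | LPN |

As in Hillar and Lim, a hard system of bilinear equations can be stored in the slices of a tensor, and a tensor can be sliced in three directions. One hidden solution of such a system affects only one slice, so it changes the rank very little. We hide about $3n$ solutions, one after another, changing direction each time.

### 1.1. Tensors and Rank

A tensor over a field $\mathbb F$ is an array $\mathcal T=[t_{ijk}]\in\mathbb F^{a\times b\times c}$. Fixing one index gives a matrix called a *slice*. The *rank* of $\mathcal T$ is the least $r$ such that
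$$\mathcal T=\sum_{i=1}^r\mathbf x_i\otimes\mathbf y_i\otimes\mathbf z_i$$
for vectors over $\mathbb F$. Its *border rank* is the least $r$ such that $\mathcal T$ lies in the Zariski closure of the tensors of rank at most $r$ over $\overline{\mathbb F}$. An algorithm approximates a quantity $R$ *within* $\alpha$ if its output lies in $[R,\alpha R]$.

**Problem 1.1.** For which $\alpha(n)$ can the rank of an $n\times n\times n$ tensor be approximated within $\alpha(n)$ in polynomial time?

Let $r_1\le r_2\le r_3$ be the dimensions of the spans of the slices in the three directions. Rank and border rank both lie between $r_3$ and $r_1r_2$, so the factor $\alpha=n$ is attainable.

Hardness within some constant factor was shown by Song et al. [2019], Bläser et al. [2018], and Swernofsky [2018]. The last of these proves NP-hardness for every factor below $1+1/1886$, which is the best published bound that we know. Baraskar et al. [2024] review these results and note that none was known for Waring rank.

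### 1.2. Model of Hardness

An *efficient algorithm* is a family of Boolean circuits of polynomial size. This includes randomized polynomial-time algorithms, since coins can be fixed by averaging. The *advantage* of a test between two distributions is the absolute difference of its acceptance probabilities.

A function is *negligible* if it is eventually smaller than every inverse polynomial. A sequence of distributions is *pseudorandom* if every efficient test has negligible advantage between it and the uniform distribution. Unless stated otherwise, $\mathbb F=\mathbb F_q$ is a fixed finite field.

### 1.3. Bilinear Systems and MinRank

Let $\rho$ be a nondecreasing integer function with $1\le\rho(m)\le m$.

**Problem 1.2 (MinRank).** Given $G_1,\dots,G_{m-1},M\in\mathbb F^{m\times m}$, find $\mathbf s\in\mathbb F^{m-1}$ with
$$\operatorname{rank}\Bigl(M-\sum_i s_iG_i\Bigr)\le\rho(m).$$

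Equivalently, one must solve the bilinear system $(M-\sum_i s_iG_i)Y=0$ with $Y$ of rank $m-\rho(m)$ [Kipnis and Shamir 1999]. When $Y$ is a single column, this is an inhomogeneous form of one of the three blocks in the bilinear feasibility problem of Hillar and Lim [2013, Section 3].

The *planted distribution* $\mathsf P_m$ chooses the $G_i$, the vector $\mathbf s$, and $U,V\in\mathbb F^{m\times\rho(m)}$ uniformly and independently, and sets
$$M=\sum_{i=1}^{m-1}s_iG_i+UV^\top. \tag{1}$$

**Definition 1.3.** MinRank is *hard for* $\rho$ if every efficient algorithm solves Problem 1.2 on $\mathsf P_m$ with negligible probability.

Random MinRank was proposed as a basis for cryptography by Courtois [2001]. Instances with about $m$ matrices of size $m$ have been studied intensively because they occur in attacks on the HFE cryptosystem [Kipnis and Shamir 1999; Tao et al. 2021]. The best algorithms that we know for this shape take time $2^{\Theta(\rho)}m^{O(1)}$ [Goubin and Courtois 2000; Bardet et al. 2020].

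The *MinRank hypothesis* will mean hardness for $\rho(m)=\lceil m^\varepsilon\rceil$ for all sufficiently small $\varepsilon>0$. Hardness for $\rho(m)\sim\log^2m$ is also consistent with the known attacks. MinRank signature schemes use many more than $m$ matrices, so our hypothesis is stronger than theirs.

Our main result is the following.

**Theorem 1.4.** *If MinRank is hard for $\rho$, then there is an efficiently samplable pseudorandom distribution on $\mathbb F^{n\times n\times n}$ supported on tensors of rank at most $4n\rho(n)$.*

This determines the exponent in Problem 1.1.

**Theorem 1.5.** *If MinRank is hard for $\rho$, then no efficient algorithm approximates rank or border rank within $n/(40\rho(n))$. In particular, under the MinRank hypothesis, neither can be approximated within $n^{1-\varepsilon}$ for any $\varepsilon>0$.*

### 1.4. Natural Proofs

We know of no explicit tensors of rank $n^{1+\varepsilon}$. Efremenko et al. [2018] proved that linear rank methods cannot give a lower bound beyond $8n$. That barrier concerns one family of methods, and recent work goes outside it [Doležálek and Michałek 2026; Lovitz 2026]. One would like a barrier that covers all efficient tests.

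Following Razborov and Rudich [1997], a *natural proof* that rank exceeds $r(n)$ is an efficient test with two properties for infinitely many $n$. It rejects every tensor of rank at most $r(n)$, and it accepts an $n^{-O(1)}$ fraction of all tensors.

**Theorem 1.6.** *If MinRank is hard for $\rho$, there is no natural proof that rank exceeds $4n\rho(n)$.*

Over $\mathbb C$, the corresponding object is a nonzero polynomial with a small circuit that vanishes on all tensors of low rank. Forbes et al. [2018] and Grochow et al. [2017] introduced such *algebraic natural proofs*. They left open whether barriers against them follow from standard cryptographic assumptions. Barriers from complexity assumptions are known for VNP [Kumar et al. 2022] and, in a weaker sense, for border completion rank [Bläser et al. 2018]. We give a cryptographic barrier for border rank.

Say that MinRank is *decisionally hard modulo primes* for $\rho$ if the following holds for every $c$ and all large $m$. For every prime $p\le2^{m^c}$, no circuit of size $m^c$ has advantage $m^{-c}$ between $\mathsf P_m$ over $\mathbb F_p$ and the uniform distribution. A *constant-free* arithmetic circuit uses the operations $+,-,\times$, the variables, and the constant $1$.

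**Theorem 1.7.** *Suppose that MinRank is decisionally hard modulo primes for $\rho$. Then, for every $c$ and all large $n$, no constant-free circuit of size $n^c$ computes a nonzero polynomial that vanishes on all complex $n\times n\times n$ tensors of rank at most $4n\rho(n)$.*

Equations of polynomial *degree* do exist in this range [Kumar and Volk 2021]. The theorem says that they are hard to evaluate.

### 1.5. Noisy Linear Equations

Polynomial gaps also follow from a hypothesis that does not mention matrix rank. Fix $0<\delta<1$ and a finite field $\mathbb K$. An instance of *learning parity with noise* (LPN) is a pair $(G,G\mathbf s+\mathbf e)$, where $G\in\mathbb K^{N\times k}$ and $\mathbf s\in\mathbb K^k$ are uniform. Each entry of $\mathbf e$ is independently uniform with probability $k^{-\delta}$ and zero otherwise.

We say that *$\delta$-LPN is hard* over a family of fields if this pair is pseudorandom whenever $N$ and $\log|\mathbb K|$ are polynomially bounded in $k$. See Alekhnovich [2003] for binary LPN with low noise, and Ishai et al. [2009] for noisy codes over large fields. Let $\omega<2.376$ be the exponent of matrix multiplication over $\mathbb F_q$ [Coppersmith and Winograd 1990].

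**Theorem 1.8.** *Let $\gamma>0$. Suppose that one of the following holds:*

1. *$\delta$-LPN is hard over the finite extensions of $\mathbb F_q$, and $\gamma<\dfrac{\delta}{1+\delta}$;*
2. *$\delta$-LPN is hard over $\mathbb F_q$ itself, and $\gamma<\dfrac{\delta(7-\omega)}{2(1+\delta)}-1$.*

*Then rank and border rank over $\mathbb F_q$ cannot be efficiently approximated within $n^\gamma$. Moreover, there is no natural proof that rank exceeds $n^{2-\gamma}$.*

The first case gives a polynomial gap for every $\delta$. The second does so when $\delta>2/(5-\omega)$, and hence for $\delta\ge0.77$.

### 1.6. Related Constructions and Scope

The closest earlier result is that of Alekhnovich [2003], who used noisy linear equations to show that non-rigid matrices can look random. Braverman and Newman [2025] and Vaikuntanathan and Zamir [2025] applied LPN recursively to obtain pseudorandom matrices with fast multiplication. We borrow their plan of repeatedly replacing a random object by a smaller one plus noise.

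The hybrid argument in Section 2 and the rerandomization in Section 3 are standard in cryptography. Considering one slice modulo the others is the basis of the substitution method used by Håstad [1990]. Our contributions are the three-directional construction of Section 2 and the two constructions of Section 7.

We do not prove NP-hardness. Our hypotheses concern random instances and are stronger than $P\ne NP$. Also, our results over $\mathbb C$ apply to algebraic computation, and not to arbitrary Turing machines.

## 2. Low rank is as hard to detect as one low-rank slice

The results of this section are unconditional and hold over every finite field.

**Definition 2.1.** Let $\mathcal T$ have slices $G_1,\dots,G_k\in\mathbb F^{a\times b}$ in a given direction. A *$\rho$-extension* of $\mathcal T$ in that direction appends the slice $\sum_i s_iG_i+UV^\top$. Here $\mathbf s\in\mathbb F^k$, $U\in\mathbb F^{a\times\rho}$, and $V\in\mathbb F^{b\times\rho}$ are uniform and independent.

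**Lemma 2.2.** *A $\rho$-extension increases rank by at most $\rho$.*

*Proof.* By symmetry, take the third direction. Write $\mathcal T=\sum_{j=1}^r\mathbf x_j\otimes\mathbf y_j\otimes\mathbf z_j$, and let $\mathbf z_j'=(\mathbf z_j,\mathbf s^\top\mathbf z_j)\in\mathbb F^{k+1}$. If $\mathbf u_i$ and $\mathbf v_i$ are the columns of $U$ and $V$, the extension equals
$$\sum_{j=1}^r\mathbf x_j\otimes\mathbf y_j\otimes\mathbf z'_j+\sum_{i=1}^{\rho}\mathbf u_i\otimes\mathbf v_i\otimes\mathbf e_{k+1}.\qquad\square$$

It is tempting to start with a few random $n\times n$ slices and extend in one direction only. The next example shows why this fails for small $\rho$.

**Example 2.3.** Suppose that $G_1,\dots,G_k$ are uniform $n\times n$ matrices and $(k+1)(\rho+1)\le n$. Consider the first $\rho+1$ columns of each of $G_1,\dots,G_k,M$.

If $M$ is uniform, these vectors are linearly independent with probability greater than $1/4$. Now let $M=\sum_i s_iG_i+E$ with $\operatorname{rank}E\le\rho$. Some nonzero $\mathbf y$ supported on the first $\rho+1$ coordinates has $E\mathbf y=0$. Then $M\mathbf y-\sum_i s_iG_i\mathbf y=0$ is a linear dependence. Gaussian elimination therefore detects the extension. $\square$

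To avoid this attack, we keep the number of slices close to their side length at every step. Let $n\ge4$ and $n_0=\lfloor\sqrt n\rfloor$. The distribution $\mathsf D_n$ begins with a uniform $n_0\times n_0\times n_0$ tensor. For $m=n_0+1,\dots,n$, it then performs three $\rho(m)$-extensions, which change the format as follows:
$$(m-1,\,m-1,\,m-1)\to(m-1,\,m-1,\,m)\to(m-1,\,m,\,m)\to(m,\,m,\,m). \tag{2}$$
Sampling takes $O(n^4)$ field operations.

**Theorem 2.4.** *Every tensor in the support of $\mathsf D_n$ has rank at most $4n\rho(n)$.*

*Moreover, suppose that a test has advantage $\eta$ between $\mathsf D_n$ and the uniform distribution. Then, for some $\sqrt n<m\le n$, there is a test with advantage at least $\eta/(3n)$ between $\mathsf P_m$ and the uniform distribution. It uses one call to the given test and $O(n^4)$ field operations.*

*Proof.* The initial tensor has rank at most $n_0^2\le n$. There are $L=3(n-n_0)\le3n$ extensions. By Lemma 2.2 and the monotonicity of $\rho$, the final rank is at most $n+3n\rho(n)\le4n\rho(n)$.

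Number the extensions $1,\dots,L$. Let $F_0$ be the initial format and $F_j$ the format after extension $j$. Define $\mathsf H_j$ by choosing a uniform tensor of format $F_j$ and applying extensions $j+1,\dots,L$. Then $\mathsf H_0=\mathsf D_n$, and $\mathsf H_L$ is uniform. By the triangle inequality, the given test has advantage at least $\eta/L$ between $\mathsf H_{j-1}$ and $\mathsf H_j$ for some $j$.

Let extension $j$ belong to round $m$ of (2). Then $m>n_0$, so $m>\sqrt n$. Just before this extension, the tensor has exactly $m-1$ slices in the direction to be extended. Their size is $a\times b$ with $a,b\in\{m-1,m\}$.

Given $(G_1,\dots,G_{m-1},M)$, keep the upper left $a\times b$ block of every matrix. Stack these blocks in the direction of extension $j$, with the block of $M$ last. Apply extensions $j+1,\dots,L$ and run the given test.

If the input is uniform, the stacked tensor is uniform of format $F_j$, so the test receives a sample of $\mathsf H_j$. If the input comes from $\mathsf P_m$, the first $m-1$ blocks form a uniform tensor of format $F_{j-1}$. By (1), the last block is their combination with coefficients $\mathbf s$, plus $U'V'^\top$. Here $U'$ consists of the first $a$ rows of $U$, and $V'$ of the first $b$ rows of $V$, so both are uniform. The test therefore receives a sample of $\mathsf H_{j-1}$. $\square$

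## 3. Detecting a low-rank slice is as hard as finding it

Definition 1.3 assumes only that the bilinear system is hard to *solve*. To pass from solving to detecting, we use the following extension of the Goldreich–Levin theorem.

**Theorem 3.1** [Goldreich et al. 2000]. *Fix $q$. There is a randomized algorithm that, given $\theta>0$ and oracle access to $h:\mathbb F_q^k\to\mathbb F_q$, runs in time polynomial in $k$ and $1/\theta$ and outputs a list. If $h(\mathbf u)=\mathbf u^\top\mathbf s$ for at least a $1/q+\theta$ fraction of all $\mathbf u$, then the list contains $\mathbf s$ with probability at least $1/2$.*

**Lemma 3.2.** *Suppose that a circuit of size $S$ has advantage $\eta$ between $\mathsf P_m$ and the uniform distribution. Then a circuit of size polynomial in $S,m,1/\eta$ solves Problem 1.2 on $\mathsf P_m$ with probability at least $\eta/(4q)$.*

*Proof.* Let the test accept $\mathsf P_m$ with probability $p_1$ and the uniform distribution with probability $p_0$. After negating it if necessary, $p_1-p_0\ge\eta$.

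Take an instance (1). Choose a uniform matrix $Z$, a uniform $c\in\mathbb F$, and a uniform $c'\in\mathbb F\setminus\{c\}$. For $\mathbf u\in\mathbb F^{m-1}$, run the test on
$$G_i'=G_i+u_iZ\quad(1\le i<m),\qquad M'=M+cZ.$$
Put $h(\mathbf u)=c$ if it accepts and $h(\mathbf u)=c'$ otherwise.

For each $\mathbf u$, the matrices $G'_1,\dots,G'_{m-1},Z$ are uniform and independent, and they are independent of $\mathbf s,U,V,c,c'$. Also,
$$M'=\sum_i s_iG_i'+UV^\top+(c-\mathbf u^\top\mathbf s)Z.$$
Conditioned on $c=\mathbf u^\top\mathbf s$, the test receives a sample of $\mathsf P_m$. Conditioned on $c\ne\mathbf u^\top\mathbf s$, it receives a uniform sample. Hence
$$\Pr[h(\mathbf u)=\mathbf u^\top\mathbf s]=\frac{p_1}{q}+\frac{q-1}{q}\cdot\frac{1-p_0}{q-1}\ge\frac1q+\frac\eta q.$$

Now average over $\mathbf u$. With probability at least $\eta/(2q)$ over the instance and $Z,c,c'$, the function $h$ agrees with $\mathbf u\mapsto\mathbf u^\top\mathbf s$ on at least a $1/q+\eta/(2q)$ fraction of inputs. Apply Theorem 3.1 and check each candidate by computing a matrix rank. $\square$

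*Proof of Theorem 1.4.* Suppose that an efficient test has advantage at least $n^{-c}$ between $\mathsf D_n$ and the uniform distribution for infinitely many $n$. For each such $n$, Theorem 2.4 gives an $m$ with $m\le n<m^2$ and a test for $\mathsf P_m$. This test has size $m^{O(1)}$ and advantage $m^{-O(1)}$.

Since $m>\sqrt n$, infinitely many values of $m$ occur. For each of them, Lemma 3.2 gives a circuit of size $m^{O(1)}$ that solves MinRank with probability $m^{-O(1)}$. This contradicts hardness. $\square$

## 4. Tensor rank is hard to approximate

We first record that random tensors have large border rank, even over $\mathbb F_2$.

**Lemma 4.1.** *A uniform tensor in $\mathbb F_q^{n\times n\times n}$ has border rank at most $n^2/10$ with probability at most $2^{-n^3/5}$.*

*Proof.* Put $r=\lfloor n^2/10\rfloor$. The variety $X$ of tensors of border rank at most $r$ is the closure of the image of a cubic map in $3nr$ variables. Thus it is irreducible, of some dimension $e\le3nr$.

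Cutting $X$ by $e$ general hyperplanes gives $\deg X$ points, all in the image of this map. Their preimage is defined by $e$ cubics and has at least $\deg X$ components. Bézout's inequality gives $\deg X\le3^e$.

A variety of dimension $e$ has at most $q^e\deg X$ points with coordinates in $\mathbb F_q$. This follows by applying [Heintz and Schnorr 1980, Proposition 2.3] to the equations $t_{ijk}^q=t_{ijk}$. The probability in question is therefore at most
$$(3q)^{3nr}q^{-n^3}\le\bigl(3^{0.3}q^{-0.7}\bigr)^{n^3}\le2^{-n^3/5}.\qquad\square$$

**Proposition 4.2.** *Suppose that a pseudorandom distribution on $\mathbb F^{n\times n\times n}$ is supported on tensors of rank at most $r(n)$. Then neither rank nor border rank can be efficiently approximated within $n^2/(10r(n))$. Also, there is no natural proof that rank exceeds $r(n)$.*

*Proof.* Such an approximation algorithm outputs at most $n^2/10$ on every tensor in the support. By Lemma 4.1, it outputs more than $n^2/10$ on almost all uniform tensors. Comparing its output with $n^2/10$ gives a test with advantage $1-o(1)$, or at least $1/3-o(1)$ if the algorithm may err with probability $1/3$.

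A natural proof is itself a test with advantage $n^{-O(1)}$ for infinitely many $n$. Both cases contradict pseudorandomness. $\square$

*Proof of Theorems 1.5 and 1.6.* Apply Proposition 4.2 and Theorem 1.4 with $r(n)=4n\rho(n)$. For the factor $n^{1-\varepsilon}$, use $\rho(m)=\lceil m^{\varepsilon'}\rceil$ with a sufficiently small $\varepsilon'<\varepsilon$. $\square$

## 5. Symmetric rank and multiplicative complexity are hard to approximate

Let $f$ be a cubic form in $n$ variables over $\mathbb F$. We consider three measures of its complexity:

- Its *Chow rank* is the least number of products of three linear forms whose sum is $f$.
- Its *Waring rank*, or symmetric rank, is the least $r$ with $f=\sum_{i=1}^r\lambda_i\ell_i^3$, where the $\ell_i$ are linear forms. Here we assume characteristic greater than $3$.
- Its *multiplicative complexity* is the least number of nonscalar multiplications in a division-free circuit for $f$.

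**Corollary 5.1.** *Under the MinRank hypothesis, none of these quantities can be efficiently approximated within $n^{1-\varepsilon}$, for any $\varepsilon>0$.*

*Proof.* The map $\mathcal T\mapsto f_{\mathcal T}=\sum t_{ijk}x_ix_jx_k$ is linear and surjective, so it sends uniform tensors to uniform cubic forms.

If $\mathcal T$ has rank at most $r$, then $f_{\mathcal T}$ has Chow rank at most $r$ and multiplicative complexity at most $2r$. Its Waring rank is at most $4r$, because
$$24abc=(a+b+c)^3-(a+b-c)^3-(a-b+c)^3+(a-b-c)^3.$$

Conversely, Chow rank is a lower bound for the other two quantities. This is clear for Waring rank. For multiplicative complexity we recall a standard argument; compare Brand et al. [2026].

After separating constant terms, write the nonscalar products of a circuit as $u_jv_j$ for $1\le j\le s$. Here $u_j$ and $v_j$ are linear combinations of variables and earlier products. Let $\ell_j$ and $\ell'_j$ be their linear parts. The quadratic part of any such combination lies in the span of the $\ell_j\ell'_j$. The cubic part of every product therefore lies in the ideal that they generate. Hence $f=\sum_{j=1}^s\ell_j\ell'_j\ell''_j$ for some linear forms $\ell_j''$.

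There are at least $q^{n^3/6}$ cubic forms. At most $q^{3n^3/20}$ of them have Chow rank at most $n^2/20$. Thus all three quantities exceed $n^2/20$ for almost all forms. An approximation within $n^2/(320\,n\rho(n))$ would therefore distinguish $\mathsf D_n$ from the uniform distribution. Choose $\rho$ as in the proof of Theorem 1.5. $\square$

## 6. Complex border rank has no small equations

*Proof of Theorem 1.7.* Let $r=4n\rho(n)$. Suppose that a constant-free circuit of size $S\le n^c$ computes a nonzero polynomial $Q$ that vanishes on the complex tensors of rank at most $r$.

By induction on the gates, $\deg Q\le2^S$, and the absolute values of the coefficients of $Q$ sum to at most $2^{2^S}$. Fix a nonzero coefficient. It has at most $2^S$ prime divisors. By Chebyshev's estimate, there are more than $2^S$ primes in the interval $(2^{S+1},2^{2S+8}]$. We may therefore choose a prime $p$ in this interval with $Q\not\equiv0\pmod p$.

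Consider the test that accepts $\mathcal T\in\mathbb F_p^{n\times n\times n}$ when $Q(\mathcal T)\ne0$. It has Boolean circuit size $n^{O(1)}$. Since $p>2\deg Q$, the Schwartz–Zippel lemma shows that it accepts a uniform tensor with probability at least $1/2$.

If $\mathcal T$ has rank at most $r$ over $\mathbb F_p$, lift the vectors of a decomposition to the integers. The resulting integer tensor has rank at most $r$, so $Q$ vanishes on it. Reducing modulo $p$ gives $Q(\mathcal T)=0$. The test thus rejects every sample of $\mathsf D_n$.

By Theorem 2.4, for some $\sqrt n<m\le n$ there is a test for $\mathsf P_m$ over $\mathbb F_p$ with advantage at least $1/(6m^2)$. Its size and $\log p$ are bounded by a fixed power of $m$. For large $n$, this contradicts the hypothesis. $\square$

The theorem also limits algorithms that use exact complex arithmetic and branch on equality, as in the model of Blum et al. [1989].

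**Corollary 6.1.** *Under the hypothesis of Theorem 1.7, no polynomial-time Blum–Shub–Smale machine over $\mathbb C$ with rational constants distinguishes tensors of rank at most $4n\rho(n)$ from tensors of border rank greater than $n^2/10$.*

*Proof.* Run such a machine on a tensor whose entries are algebraically independent over $\mathbb Q$. By counting dimensions, this tensor has border rank at least $n^2/3$.

Represent each value along the computation path by a numerator and a denominator. These polynomials have a constant-free circuit of polynomial size. Let $Q$ be the product of the numerators of all divisors and of all tested values that are not identically zero.

Then $Q\ne0$, and every tensor with $Q(\mathcal T)\ne0$ follows the same path and receives the same answer. So $Q$ vanishes on the tensors of rank at most $4n\rho(n)$. This contradicts Theorem 1.7. $\square$

## 7. Noisy linear equations give pseudorandom low-rank tensors

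We use the familiar fact that LPN hides a low-rank matrix behind sparse noise [Alekhnovich 2003].

**Lemma 7.1.** *Suppose that $\delta$-LPN is hard over $\mathbb K$ and that $k\le N\le k^{O(1)}$. Let $G\in\mathbb K^{N\times k}$ and $S\in\mathbb K^{k\times N}$ be uniform, and let the entries of $E\in\mathbb K^{N\times N}$ be independent LPN noise. Then $GS+E$ is pseudorandom. Except with negligible probability, $E$ has at most $2N^2k^{-\delta}$ nonzero entries.*

*Proof.* Replace the columns of $GS+E$ by uniform columns one at a time. Given $G$, all columns other than the one being replaced can be sampled. Thus advantage $\eta$ against the matrix gives advantage $\eta/N$ against LPN. The last assertion is the Chernoff bound. $\square$

We may condition on the bound for $E$ without affecting pseudorandomness. It remains to arrange the entries of $GS+E$ into a tensor in which both summands have small rank. We regard a tensor as the bilinear map $(\mathbf x,\mathbf y)\mapsto\bigl(\sum_{i,j}t_{ijl}x_iy_j\bigr)_l$. Rank is subadditive, and it does not increase when the inputs are replaced by linear functions of new inputs.

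*Proof of Theorem 1.8(1).* Take $\mathbb K=\mathbb F_{q^n}$, $N=n$, and $k=\lceil n^{1/(1+\delta)}\rceil$. Identify $\mathbb K$ with $\mathbb F_q^n$ by choosing a basis. The matrix $GS+E$ then becomes a pseudorandom $n\times n\times n$ tensor over $\mathbb F_q$. Its bilinear map $\mathbb F_q^n\times\mathbb F_q^n\to\mathbb K$ is
$$(\mathbf x,\mathbf y)\mapsto\sum_{t=1}^k\Bigl(\sum_i x_iG_{it}\Bigr)\Bigl(\sum_jS_{tj}y_j\Bigr)+\sum_{E_{ij}\ne0}x_iy_jE_{ij}.$$

The first sum consists of $k$ multiplications in $\mathbb K$. Multiplication in $\mathbb F_{q^n}$ has rank $O(n)$ over $\mathbb F_q$ [Chudnovsky and Chudnovsky 1988; Shparlinski et al. 1992]. Each term of the second sum has rank one over $\mathbb F_q$, although it contains $n$ entries of the tensor. The total rank is therefore
$$O\bigl(kn+n^2k^{-\delta}\bigr)=O\bigl(n^{2-\delta/(1+\delta)}\bigr).$$
Proposition 4.2 completes the proof. $\square$

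Over $\mathbb F_q$ itself, each noisy entry costs a full unit of rank. We then need $k>n$, and fast matrix multiplication keeps the first summand small.

*Proof of Theorem 1.8(2).* First let $n=w^2$. Put
$$N=w^3,\qquad\kappa=\frac{7-\omega}{2(1+\delta)},\qquad k=\lceil n^\kappa\rceil.$$
The hypothesis says that $0<\gamma<\kappa\delta-1$. This forces $\kappa>1$ and $\delta>2/(5-\omega)\ge2/3$. Since $\omega\ge2$, it follows that $\kappa<3/2$. Hence $w\le k\le N$.

Index the rows of $GS+E$ by $(i,\alpha)\in[n]\times[w]$ and the columns by $(j,\beta)\in[n]\times[w]$. Define
$$t_{i,j,(\alpha,\beta)}=(GS+E)_{(i,\alpha),(j,\beta)}.$$
This only rearranges the entries, so it gives a pseudorandom $n\times n\times n$ tensor.

The part coming from $GS$ sends $(\mathbf x,\mathbf y)$ to the matrix product $XY$, where
$$X_{\alpha t}=\sum_i x_iG_{(i,\alpha),t},\qquad Y_{t\beta}=\sum_jS_{t,(j,\beta)}\,y_j.$$
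Here $X$ is $w\times k$ and $Y$ is $k\times w$. Their product is a sum of $\lceil k/w\rceil$ products of $w\times w$ matrices. This part therefore has rank at most $n^{\kappa+(\omega-1)/2+o(1)}$.

The part coming from $E$ has rank at most $2N^2k^{-\delta}\le2n^{3-\kappa\delta}$. Our choice of $\kappa$ makes the two exponents equal, so the total rank is at most $n^{2-(\kappa\delta-1)+o(1)}$.

For general $n$, use the next larger square and delete the surplus slices. This preserves pseudorandomness and does not increase rank. Now apply Proposition 4.2. $\square$

## 8. Open problems

Our reductions certify large rank only by counting. A worst-case reduction would seem to need a different kind of lower bound.

**Problem 8.1.** Is it NP-hard, under randomized reductions, to approximate the rank of a $3$-tensor within every constant factor?

Corollary 6.1 does not cover algorithms that use order or absolute values. The distinction matters, since nuclear norm minimization solves low-rank recovery problems with Gaussian data [Recht et al. 2010].

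**Problem 8.2.** Is real tensor rank hard to approximate within a polynomial factor on a Turing machine, under a standard hypothesis?

As $\delta\to1$, the construction in Theorem 1.8(1) reaches rank $n^{3/2+\varepsilon}$ and no lower.

**Problem 8.3.** Does LPN imply that tensors of rank $n^{1+\varepsilon}$ can be pseudorandom?

## 9. Conclusion

If random MinRank instances are hard to solve, then the elementary factor-$n$ estimate of tensor rank has the best possible exponent. Under the same hypothesis, a proof of an $n^{1+\varepsilon}$ lower bound must use a property that is either rare or hard to recognize. The reductions can also be read in the other direction. Any substantially better estimate of tensor rank would give a new algorithm for bilinear systems that cryptanalysts have studied for more than twenty-five years.
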